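# A Banach space that is not weakly compactly generated but whose bidual is

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a Banach space $Y$ of density $\mathfrak c$ which is not weakly compactly generated (WCG), although $Y^{**}$ is WCG, and even Hilbert generated. This answers in the negative the old question of whether weak compact generation passes from $X^{**}$ to $X$. As a consequence, we determine all possible sets $\{n: X^{(n)}\text{ is WCG}\}$. The proof uses the diagonal argument for Reznichenko families of trees with which Avilés obtained weakly countably determined spaces of high complexity.

## 1. Introduction

A Banach space is *weakly compactly generated* (WCG) if it is the closed linear span of a weakly compact set. It is *Hilbert generated* if some bounded operator from a Hilbert space into it has dense range. Hilbert generated spaces are WCG, and both properties pass to quotients and finite direct sums.

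Two basic heredity problems for WCG spaces were settled in 1974. Rosenthal [15] showed that a subspace of a WCG space need not be WCG. Johnson and Lindenstrauss [11] showed that $X$ need not be WCG when $X^*$ is. See [13] and [17] for background. Their examples leave the following question, which to my knowledge has remained open.

> **Problem.** If $X^{**}$ is WCG, must $X$ be WCG?

### Previous results

The answer is positive in each of these cases:

- $X$ is complemented in $X^{**}$ (trivially);
- $X^*$ is WCG (Johnson and Lindenstrauss [11]), or more generally $X$ is Asplund (Fabian [7]);
- $X^{**}/X$ is separable (Valdivia [16]);
- the density of $X$ is less than the bounding number $\mathfrak b$ (Avilés [4, Corollary 7]).

The closest negative result I know is due to Argyros and Mercourakis [3]. They constructed a WCG space $X$ with WCG bidual, and a non-WCG subspace $X_0\subset X$ with $X/X_0$ reflexive. In their example $X_0^{**}$ is not WCG, so it does not decide the Problem.

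### New results

We write $\simeq$ for linear isomorphism and $X^{(n)}$ for the $n$-th dual, with $X^{(0)}=X$.

**Theorem A.** *There are Banach spaces $Y\subset W$, both of density $\mathfrak c$, such that:*

1. *$W$ is Hilbert generated and $W^{**}\simeq W$;*
2. *$Y^*\simeq W^*$;*
3. *$W/Y\simeq Y^{**}/Y\simeq \ell_2(\mathfrak c)$;*
4. *$Y$ is not WCG.*

*In particular, $Y$ is not WCG, while $Y^{**},Y^{(4)},Y^{(6)},\dots$ are all isomorphic to the Hilbert generated space $W$.*

The example also completes the description of how weak compact generation can vary along the sequence of duals. Put
$$\Omega(X)=\{n\ge 0: X^{(n)}\text{ is WCG}\}.$$

**Theorem B.** *A set $\Omega\subset\{0,1,2,\dots\}$ equals $\Omega(X)$ for some Banach space $X$ if and only if:*

- *(a) whenever $n\ge1$ and $n+2\in\Omega$, also $n\in\Omega$;*
- *(b) if $1\in\Omega$ and $2\in\Omega$, then $0\in\Omega$.*

The new cases are those with $2\in\Omega$ and $0\notin\Omega$. The others follow from classical results.

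### The method

A Reznichenko family consists of many trees on overlapping sets of nodes, arranged so that nodes chosen in different trees have common immediate successors. Avilés [5, Section 4], extending work of Argyros, Arvanitakis and Mercourakis [2], exploits the following diagonal principle. If the nodes are split into countably many pieces and the pieces are suitably matched with trees, then some piece is "successively dense" in a tree matched with it. He uses this to rule out determining functions of prescribed complexity. We use a simple form of it, Lemma 2, to rule out weakly compact generating sets. Putting James tree norms on Reznichenko trees is an idea of Argyros and Mercourakis [3].

The new ingredient makes the obstruction disappear in the bidual. We index the trees by pairs $(i,j)$, link them by copies of James's space running in the $j$ direction, and impose equations of the form
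$$\sum_{j=1}^\infty y(v_{\gamma,i,j})=2^{-i}\,y(r_\gamma).$$
A vector of $Y$ with $y(r_\gamma)\ne0$ must then have a coordinate of controlled size at some finite $j$, and the tree indexed by $(i,j)$ detects it. An element of $Y^{**}$ can satisfy the corresponding equation by placing its mass "at $j=\infty$", where no tree detects it.

### Quoted results

Spaces are real, and $\mathbb N=\{1,2,\dots\}$. Besides elementary duality theory, Theorem A uses only two classical results.

**(AL)** (Amir and Lindenstrauss [1]; see also [8, Chapter 13].) *If $X$ is WCG, there is a linearly dense set $M\subset X$ such that $\{x\in M:|f(x)|>\varepsilon\}$ is finite for every $f\in X^*$ and every $\varepsilon>0$.*

**(LS)** (Lindenstrauss and Stegall [14]; see also [9].) *The dual of James's space [10] on the dyadic tree is the norm-closed linear span of the coordinate functionals and the branch functionals.*

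The terms in (LS) are recalled in the next section.

## 2. James spaces on forests

A *forest* is a partially ordered set $F$ in which the strict predecessors of each point form a finite chain. Their number is the *level* of the point. A *segment* is a nonempty chain $S$ such that $s\le u\le t$ and $s,t\in S$ imply $u\in S$. A *branch* is an infinite downward closed chain. Every infinite segment is a branch with finitely many points removed.

For $x:F\to\mathbb R$ put
$$\|x\|=\sup\Bigg(\sum_{k=1}^m\Big(\sum_{s\in S_k}x(s)\Big)^2\Bigg)^{1/2},$$
where the supremum is over finite families of pairwise disjoint finite segments. Let $JT(F)$ be the completion of the finitely supported functions in this norm. We write $e_s$ and $e_s^*$ for the unit vectors and the coordinate functionals. The following facts are elementary.

**(J1)** On vectors supported by an antichain, the norm is the $\ell_2$ norm.

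**(J2)** If $A\subset F$ is downward closed, then $P_Ax=x1_A$ defines a projection of norm at most one, since $S\cap A$ is a segment or empty for every segment $S$. If an increasing net of downward closed sets $A_\lambda$ has union $A$, then $P_{A_\lambda}x\to P_Ax$ for all $x\in JT(F)$. Indeed, this holds for finitely supported $x$, and the projections are uniformly bounded.

In particular, the coordinate functionals separate points. We therefore regard elements of $JT(F)$ as countably supported functions on $F$.

**(J3)** Each segment $S$, finite or infinite, defines a bounded functional
$$S^*(x)=\sum_{s\in S}x(s).$$
The series, summed in increasing order, converges by (J2). For pairwise disjoint segments $S_k$ we have $\sum_k S_k^*(x)^2\le\|x\|^2$. Consequently $\|\sum_k a_kS_k^*\|\le(\sum_k a_k^2)^{1/2}$.

The next lemma is known; see Brackebusch [6]. For completeness we deduce it from (LS).

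**Lemma 1.** *Let $Z=JT(F)$ and*
$$H(F)=\{\varphi\in Z^{**}:\varphi(e_s^*)=0\text{ for all }s\in F\}.$$
*Then $Z^{**}=Z\oplus H(F)$, and $H(F)$ is isometric to $\ell_2(\mathcal B)$, where $\mathcal B$ is the set of branches of $F$.*

*Proof.* **Step 1: the decomposition.** Let $\varphi\in Z^{**}$ and put $z(s)=\varphi(e_s^*)$. By (J3), $\|z\|\le\|\varphi\|$. Given $\varepsilon>0$, choose disjoint finite segments $S_1,\dots,S_m$ with
$$\sum_k\Big(\sum_{s\in S_k}z(s)\Big)^2>\|z\|^2-\varepsilon^2.$$
Let $A$ be any finite downward closed set containing them. For every segment $S$, the set $S\setminus A$ is empty or is a segment disjoint from all the $S_k$. Hence $\|z-z1_A\|\le\varepsilon$.

It follows that $z\in Z$, and then $\varphi-z\in H(F)$. Also $Z\cap H(F)=\{0\}$, since the coordinates separate the points of $Z$.

**Step 2: the segment functionals are linearly dense in $Z^*$.** Let $f\in Z^*$. Applying (J1) to each level shows that $f(e_s)\neq0$ for only countably many $s$. Thus $f=f\circ P_A$ for a countable downward closed set $A$. The range of $P_A$ is isometrically $JT(A)$.

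Fix an injection $\nu:A\to\mathbb N$, and let $\mathbb D$ be the dyadic tree of finite $0$–$1$ words. If $s_0<\dots<s_m=s$ lists the points below or equal to $s\in A$, put
$$\theta(s)=0^{\nu(s_0)}1\,0^{\nu(s_1)}1\cdots0^{\nu(s_m)}1\in\mathbb D.$$
Then $s\le t$ if and only if $\theta(s)\le\theta(t)$. So the preimage under $\theta$ of a segment is a segment or empty.

Conversely, disjoint segments $[s,t]$ and $[s',t']$ of $A$ give disjoint segments $[\theta s,\theta t]$ and $[\theta s',\theta t']$ of $\mathbb D$. Indeed, if the latter had a common point $u$, then $s$ and $s'$ would be comparable, say $s\le s'$. Then $\theta s'\le u\le\theta t$ would give $s'\in[s,t]$.

Hence $Ue_s=e_{\theta(s)}$ defines an isometric embedding $U:JT(A)\to JT(\mathbb D)$. By Hahn–Banach, $f=g\circ U\circ P_A$ for some $g\in JT(\mathbb D)^*$. By (LS), $g$ is a norm limit of linear combinations of segment functionals $S^*$. Each $S^*\circ U\circ P_A$ is zero or equals $(\theta^{-1}S)^*$. This proves Step 2.

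**Step 3: identification of $H(F)$.** Let $B=\overline{\operatorname{span}}\{e_s^*:s\in F\}$. By Step 2, the classes of the branch functionals are linearly dense in $Z^*/B$.

Take distinct branches $b_1,\dots,b_m$ and scalars $a=(a_1,\dots,a_m)$, and put $f=\sum_k a_kb_k^*$. Suitable tails of these branches are disjoint, so $\operatorname{dist}(f,B)\le\|a\|_2$ by (J3).

Let $s_{k,n}$ be the point of $b_k$ at level $n$, and put $x_n=\sum_k a_ke_{s_{k,n}}$. For large $n$ we have $\|x_n\|=\|a\|_2$ and $f(x_n)=\|a\|_2^2$. Moreover $g(x_n)\to0$ for every $g\in B$. Hence $\operatorname{dist}(f,B)=\|a\|_2$.

Thus $Z^*/B$ is isometric to $\ell_2(\mathcal B)$, and so is its dual $H(F)$. ∎

## 3. The trees and the diagonal lemma

Let $\Gamma$ be the set of ordinals less than $\mathfrak c$, and let $I=\mathbb N\times\mathbb N$. Since $|\Gamma^I|=\mathfrak c$, there is a map $\gamma\mapsto\sigma_\gamma$ from $\Gamma$ to $\Gamma^I$ which takes every value $\mathfrak c$ times. For $n\in I$ and $0<\gamma<\mathfrak c$, define
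$$p_n(\gamma)=\begin{cases}\sigma_\gamma(n)&\text{if }\sigma_\gamma(n)<\gamma,\\ 0&\text{otherwise.}\end{cases}$$
Every countable subset of $\Gamma$ is bounded, because $\mathfrak c$ has uncountable cofinality. Therefore:

**(R)** *For every family $(\delta_n)_{n\in I}$ in $\Gamma$, there are $\mathfrak c$ many $\gamma>0$ such that $p_n(\gamma)=\delta_n$ for all $n\in I$.*

Since $p_n(\gamma)<\gamma$, iterating $p_n$ leads from any $\gamma$ to $0$ in finitely many steps. Let $T_n$ be the tree on $\Gamma$ with root $0$ in which $p_n(\gamma)$ is the immediate predecessor of $\gamma$. If $\delta$ precedes $\gamma$ in $T_n$, then $\delta<\gamma$ as ordinals.

Property (R) is the only feature of Reznichenko families that we need. It gives the following version of the diagonal lemma of [2] and [5, Section 4].

**Lemma 2.** *If $\Gamma=\bigcup_{n\in I}D_n$, then there is $n\in I$ such that every $\delta\in\Gamma$ has uncountably many immediate successors in $T_n$ that belong to $D_n$.*

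*Proof.* Otherwise, for each $n$ choose $\delta_n$ such that
$$C_n=\{\gamma\in D_n\setminus\{0\}:p_n(\gamma)=\delta_n\}$$
is countable. Every $\gamma$ given by (R) for this family lies in some $D_n$, and hence in $C_n$. So the countable set $\bigcup_nC_n$ has $\mathfrak c$ elements, a contradiction. ∎

## 4. The spaces $W$ and $Y$

Let $F$ be the forest with the distinct nodes
$$r_\gamma,\qquad v_{\gamma,i,j},\qquad h_{\gamma,i,j}\qquad(\gamma\in\Gamma,\ i,j\in\mathbb N),$$
ordered as the disjoint union of the following mutually incomparable components:

- the singletons $\{r_\gamma\}$;
- for each $(\gamma,i)$, the chain $V_{\gamma,i}=\{v_{\gamma,i,1}<v_{\gamma,i,2}<\cdots\}$;
- for each $(i,j)$, the set $\{h_{\gamma,i,j}:\gamma\in\Gamma\}$, ordered as a copy of $T_{(i,j)}$.

We call $\gamma$ the *index* of the nodes $r_\gamma$, $v_{\gamma,i,j}$ and $h_{\gamma,i,j}$. There are countably many nodes of each index. Put $Z=JT(F)$, and define the closed subspace
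$$W=\{z\in Z:\ z(h_{\gamma,i,j})=2^{-j}z(v_{\gamma,i,j})\text{ for all }\gamma,i,j\}.\tag{1}$$

Let $E=\ell_2(\Gamma\times\mathbb N)$, and define $Q:W\to E$ by
$$(Qz)(\gamma,i)=V_{\gamma,i}^*(z)-2^{-i}z(r_\gamma).$$
By (J3), both $\sum_{\gamma,i}V_{\gamma,i}^*(z)^2$ and $\sum_{\gamma,i}4^{-i}z(r_\gamma)^2$ are at most $\|z\|^2$. So $Q$ is bounded. Our space is
$$Y=\ker Q=\Big\{y\in W:\ \sum_{j=1}^\infty y(v_{\gamma,i,j})=2^{-i}y(r_\gamma)\text{ for all }\gamma,i\Big\}.\tag{2}$$

We shall use the following vectors of $W$:
$$u_\gamma=e_{r_\gamma},\qquad u_{\gamma,i,j}=e_{v_{\gamma,i,j}}+2^{-j}e_{h_{\gamma,i,j}}.$$

**Lemma 3.** *These vectors are linearly dense in $W$, and $W$ is Hilbert generated.*

*Proof.* Let $W_0$ be their closed linear span, and fix $z\in W$. For $\alpha\le\mathfrak c$, let $F_\alpha$ be the set of nodes of index less than $\alpha$. It is downward closed, because every tree order is compatible with the ordinal order. We prove by induction on $\alpha$ that $P_{F_\alpha}z\in W_0$.

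The case $\alpha=0$ is trivial, and limit steps follow from (J2). For the step from $\alpha$ to $\alpha+1$, put
$$A_m=F_\alpha\cup\{r_\alpha\}\cup\{v_{\alpha,i,j},\,h_{\alpha,i,j}:i,j\le m\}.$$
These sets are downward closed and increase to $F_{\alpha+1}$. By (1),
$$P_{A_m}z=P_{F_\alpha}z+z(r_\alpha)u_\alpha+\sum_{i,j\le m}z(v_{\alpha,i,j})u_{\alpha,i,j}\in W_0.$$
So $P_{F_{\alpha+1}}z\in W_0$ by (J2). Taking $\alpha=\mathfrak c$ gives $z\in W_0$.

Now consider the family $\{u_\gamma:\gamma\in\Gamma\}$ and, for $i,j\in\mathbb N$ and $m\ge0$, the families
$$\{u_{\gamma,i,j}:\gamma\text{ has level }m\text{ in }T_{(i,j)}\}.\tag{3}$$
Each family consists of disjointly supported vectors whose supports lie in a single antichain of $F$. By (J1), its closed span is a Hilbert space, in which the family is orthogonal. Enumerate these countably many subspaces as $E_1,E_2,\dots$. The operator
$$\Big(\bigoplus_kE_k\Big)_{\ell_2}\to W,\qquad (x_k)\mapsto\sum_k2^{-k}x_k,$$
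is bounded and has dense range. ∎

Identify $W^{**}$ with $W^{\perp\perp}\subset Z^{**}$, and put $H=W^{\perp\perp}\cap H(F)$.

**Lemma 4.** *We have $W^{**}=W\oplus H$, and $H$ is a Hilbert space of density at most $\mathfrak c$.*

*Proof.* Let $\varphi\in W^{\perp\perp}$. By Lemma 1, $\varphi=z+\psi$ with $z\in Z$ and $\psi\in H(F)$. Both $\varphi$ and $\psi$ vanish on every functional
$$e^*_{h_{\gamma,i,j}}-2^{-j}e^*_{v_{\gamma,i,j}}.$$
Hence $z\in W$, and so $\psi\in H$. The second assertion follows from Lemma 1, since $F$ has at most $\mathfrak c^{\aleph_0}=\mathfrak c$ branches. ∎

## 5. The duals of $Y$

We identify $E^{**}$ with $E$.

**Lemma 5.** *There is an operator $R:E\to W^{**}$ such that $\|R\|\le1$, $Q^{**}R=\mathrm{id}_E$ and $R(E)\subset H$.*

*Proof.* For finitely supported $a\in E$ and $j\in\mathbb N$, put
$$R_ja=\sum_{\gamma,i}a(\gamma,i)\,u_{\gamma,i,j}\in W.$$
Then $QR_ja=a$. For fixed $j$, the nodes $v_{\gamma,i,j}$ form an antichain. By (J1) and the triangle inequality,
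$$\|R_ja\|\le\|a\|_2+2^{-j}\|a\|_1.$$
Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and define
$$Ra=w^*\text{-}\lim_{j\to\mathcal U}R_ja\in W^{**}.$$
This map is linear, and $\|Ra\|\le\|a\|_2$. Weak\* continuity of $Q^{**}$ gives $Q^{**}Ra=a$. For each node $s$ we have $(R_ja)(s)=0$ for all large $j$, so $Ra\in H$. Finally, extend $R$ to $E$ by continuity. ∎

**Proof of Theorem A(1)–(3).** Define $L:W^*\to E^*$ by $(Lf)(a)=(Ra)(f)$. Lemma 5 gives $LQ^*=\mathrm{id}_{E^*}$. Thus $Q^*$ is an isomorphic embedding with complemented range. Consequently $Q$ is onto, $Y^\perp=Q^*(E^*)$, and $Y^{**}$ is canonically identified with $\ker Q^{**}$. We obtain
$$W/Y\simeq E,\qquad W^*\simeq Y^*\oplus E^*,\qquad W^{**}=Y^{**}\oplus R(E).\tag{4}$$
By Lemmas 3 and 4, $W^{**}$ is Hilbert generated. So (4) already shows that **$Y^{**}$ is Hilbert generated**.

To get the stated isomorphisms, let
$$\Delta=\{\gamma>0:p_n(\gamma)=0\text{ for all }n\in I\}.$$
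By (R), $|\Delta|=\mathfrak c$, and $\Delta$ lies in level $1$ of every tree. The vectors $u_{\gamma,1,1}-u_{\gamma,1,2}$ belong to $Y$. Since the families (3) are bounded and orthogonal, the formula
$$a\mapsto\sum_{\gamma\in\Delta}a_\gamma(u_{\gamma,1,1}-u_{\gamma,1,2})$$
defines a bounded operator $\ell_2(\Delta)\to Y$. It has the bounded left inverse $z\mapsto(z(v_{\gamma,1,1}))_{\gamma\in\Delta}$, which is defined on all of $W$.

So both $Y$ and $W$ contain complemented copies of $\ell_2(\mathfrak c)$. Since $|F|=\mathfrak c$, both have density $\mathfrak c$. Moreover, adding a Hilbert summand of density at most $\mathfrak c$ changes neither space up to isomorphism. Lemma 4 and (4) now give
$$W^{**}=W\oplus H\simeq W,\qquad W^*\simeq(Y\oplus E)^*\simeq Y^*.$$

Finally, $\ker Q^{**}\cap W=Y$, and $\ker Q^{**}+W=W^{**}$ because $Q$ is onto. Hence
$$Y^{**}/Y\simeq W^{**}/W\simeq H.$$
The Hilbert space $H$ has density at most $\mathfrak c$ and contains $R(E)\simeq E$. Therefore $H\simeq\ell_2(\mathfrak c)$. ∎

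## 6. The space $Y$ is not WCG

**Proof of Theorem A(4).** Suppose that $Y$ is WCG, and let $M\subset Y$ be as in (AL). In particular, each functional on $Y$ is nonzero at only countably many elements of $M$.

**Step 1: a vector for each index.** For $\gamma\in\Gamma$, the vector
$$u_\gamma+\sum_{i=1}^\infty2^{-i}u_{\gamma,i,1}$$
belongs to $Y$, and its $r_\gamma$-coordinate is $1$. Since $M$ is linearly dense in $Y$, we can choose
$$y_\gamma\in M\quad\text{with}\quad y_\gamma(r_\gamma)\ne0.$$

**Step 2: control of supports.** For $y\in Y$, let $\operatorname{ind}(y)$ be the set of indices of the nodes at which $y$ is nonzero. This set is countable, and $\gamma\in\operatorname{ind}(y_\gamma)$.

Fix $\delta\in\Gamma$. There are only countably many nodes of index $\delta$, so only countably many $y\in M$ satisfy $\delta\in\operatorname{ind}(y)$. Hence the set
$$C(\delta)=\bigcup\{\operatorname{ind}(y):y\in M,\ \delta\in\operatorname{ind}(y)\}$$
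is countable. Since $\delta\in\operatorname{ind}(y_\delta)$ and $\gamma\in\operatorname{ind}(y_\gamma)$, we have
$$\gamma\notin C(\delta)\ \Longrightarrow\ \gamma\notin\operatorname{ind}(y_\delta)\ \text{ and }\ \delta\notin\operatorname{ind}(y_\gamma).\tag{5}$$

**Step 3: a countable cover of $\Gamma$.** For $(i,j)\in I$, put
$$D_{(i,j)}=\{\gamma\in\Gamma:\ |y_\gamma(v_{\gamma,i,j})|>4^{-i}2^{-j}\}.$$
These sets cover $\Gamma$. Indeed, given $\gamma$, choose $i$ with $|y_\gamma(r_\gamma)|>2^{-i}$. If $\gamma\notin D_{(i,j)}$ for every $j$, then (2) gives
$$4^{-i}<2^{-i}|y_\gamma(r_\gamma)|=\Big|\sum_{j=1}^\infty y_\gamma(v_{\gamma,i,j})\Big|\le\sum_{j=1}^\infty4^{-i}2^{-j}=4^{-i},$$
which is impossible.

**Step 4: diagonalization.** By Lemma 2, there is $(i,j)\in I$ such that every point of $\Gamma$ has uncountably many immediate successors in $T_{(i,j)}$ that belong to $D_{(i,j)}$. Starting from $\gamma_0=0$, we can therefore choose $\gamma_1,\gamma_2,\dots$ recursively so that
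$$p_{(i,j)}(\gamma_k)=\gamma_{k-1},\qquad \gamma_k\in D_{(i,j)}\setminus\bigcup_{l<k}C(\gamma_l)\qquad(k\ge1).$$
By (5), $\gamma_l\notin\operatorname{ind}(y_{\gamma_k})$ whenever $k\ne l$. In particular, the vectors $y_{\gamma_k}$ are distinct.

The set $S=\{h_{\gamma_l,i,j}:l\ge1\}$ is a segment of $F$, so $S^*$ restricts to a bounded functional on $Y$. For $k\ge1$, the only node of $S$ at which $y_{\gamma_k}$ can be nonzero is $h_{\gamma_k,i,j}$. Using (1), we get
$$|S^*(y_{\gamma_k})|=|y_{\gamma_k}(h_{\gamma_k,i,j})|=2^{-j}|y_{\gamma_k}(v_{\gamma_k,i,j})|>4^{-i-j}.$$
Thus $|S^*|$ exceeds $4^{-i-j}$ at infinitely many elements of $M$, contradicting (AL). This completes the proof of Theorem A. ∎

## 7. Which duals can be WCG

For Theorem B we use two more published results.

**(JL)** (Johnson and Lindenstrauss [11].) *If $X^*$ is WCG and $X$ is a subspace of a WCG space, then $X$ is WCG.*

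**(L)** (Lindenstrauss [12].) *For every separable Banach space $X$ there is a separable Banach space $G$ with $G^{**}/G\simeq X$.*

**Proof of Theorem B.** Condition (a) is necessary because every dual space is complemented in its bidual. Condition (b) is necessary by (JL).

For sufficiency, write $\mathsf{Ev}=\{0,2,4,\dots\}$ and $\mathsf{Od}=\{1,3,5,\dots\}$. Note that $\Omega(X_1\oplus X_2)=\Omega(X_1)\cap\Omega(X_2)$.

*Basic examples.* Let $JT=JT(\mathbb D)$, and let $B\subset JT^*$ be the closed span of the coordinate functionals. Both $JT$ and $B$ are separable. By Lemma 1, $B^*\simeq JT$, and every even dual of $JT$ is isomorphic to the direct sum of $JT$ and a Hilbert space.

The space $JT^*$ is nonseparable, since $\mathbb D$ has uncountably many branches. Its weakly compact subsets are metrizable, hence separable, because $JT$ is separable. So $JT^*$ is not WCG. Using (a), we obtain
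$$\Omega(JT)=\mathsf{Ev},\qquad\Omega(JT^*)=\mathsf{Od},\qquad\Omega(B)=\{0\}\cup\mathsf{Od}.$$
Theorem A, together with (b) and (a), gives
$$\Omega(Y)=\mathsf{Ev}\setminus\{0\}.$$

*Shifting.* Let $X$ and $G$ be as in (L). Then $G$, $G^*$ and $G^{**}$ are separable, and $G^{***}\simeq G^*\oplus X^*$. Hence, for $n\ge1$, the space $G^{(n+2)}$ is isomorphic to the direct sum of a separable space and the spaces $X^{(m)}$ with $1\le m\le n$ and $m\equiv n\pmod 2$. By (a), it is WCG exactly when $X^{(n)}$ is. Thus
$$\Omega(G)=\{0,1\}\cup(\Omega(X)+2).$$
Iterating from $JT$ and from $B$, we realize for every $k\ge0$ the sets
$$\mathsf{Ev}\cup\{n:n<2k\}\qquad\text{and}\qquad\mathsf{Od}\cup\{n:n\le2k\}.$$
The set of all nonnegative integers is realized by $\ell_2$.

*The general case.* Let $\Omega$ satisfy (a) and (b). By (a), both $\mathsf{Ev}\cup\Omega$ and $\mathsf{Od}\cup\{0\}\cup\Omega$ are among the sets just realized. Their intersection is $\Omega\cup\{0\}$, so a direct sum gives a space $X$ with $\Omega(X)=\Omega\cup\{0\}$.

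If $0\in\Omega$, we are done. Otherwise (b) and (a) show that $\Omega\subset\mathsf{Od}$ or $\Omega\subset\mathsf{Ev}\setminus\{0\}$. In the first case take $X\oplus JT^*$, and in the second take $X\oplus Y$. ∎

## 8. The density of a counterexample

**Corollary C.** *If $\mathfrak b=\mathfrak c$, then a non-WCG space of density $\kappa$ with WCG bidual exists if and only if $\kappa\ge\mathfrak c$. The existence of such a space of density $\aleph_1$ is independent of ZFC.*

*Proof.* For $\kappa\ge\mathfrak c$, take $Y\oplus\ell_2(\kappa)$. By [4, Corollary 7], a subspace of a WCG space is itself WCG if its density is less than $\mathfrak b$. So every example has density at least $\mathfrak b$. In particular, an example of density $\aleph_1$ exists under the continuum hypothesis, and none exists under the consistent assumption $\mathfrak b>\aleph_1$. ∎

In ZFC, the least density of a counterexample therefore lies between $\mathfrak b$ and $\mathfrak c$. We do not determine it when $\mathfrak b<\mathfrak c$.
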